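\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prob}[thm]{Problem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Ax}{\mathrm{Ax}}
\newcommand{\alg}{\mathrm{alg}}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Finite undecidability and finitely axiomatisable fields]{Finite Undecidability in Fields: Algebraically Bounded Fields \& Finitely Axiomatisable Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

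\begin{abstract}
In every characteristic we construct an infinite field whose complete theory, in the language of rings, is axiomatised by one sentence. This answers a question of Kaplan. It also answers a question of Tyrrell: not every infinite field is finitely undecidable. Our examples are large. In the other direction, we prove that every infinite algebraically bounded field is finitely undecidable, and deduce the same for all P$p$C fields.
\end{abstract}
\maketitle

\section{Introduction}

Our starting point is a folklore question, raised by I.\ Kaplan at Oberwolfach in 2016 (see \cite[Problem 1.1]{T2}). Fields are considered in the language of rings $\LL_r$.

\begin{prob}\label{p1}
Can the complete theory of an infinite field be finitely axiomatisable?
\end{prob}

Such a theory would be decidable, so any field with the following property is ruled out.

\begin{definition}
A field $K$ is \emph{finitely undecidable} if no sentence true in $K$ has a decidable set of consequences.
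\end{definition}

Ziegler \cite{Z} established this property for algebraically closed, real closed and $p$-adically closed fields, and Shlapentokh \& Videla \cite{SV} extended his method. Tyrrell treated separably closed fields and, in the language of valued fields, many henselian fields \cite{T1}. He then treated all PAC and PRC fields \cite{T2}. For P$p$C fields he showed that the bounded ones are not finitely axiomatisable, and left finite undecidability open. He also asked the general question \cite[Problem 1.3]{T2}:

\begin{prob}\label{p2}
Does finite undecidability fail for some infinite field?
\end{prob}

We answer both problems positively.

\begin{thmA}
For every $p$, prime or zero, there is an infinite field of characteristic $p$ whose complete $\LL_r$-theory is finitely axiomatisable. The field can be taken to be large.
\end{thmA}

So the theorem of \cite{T2} does not extend to all infinite fields, or even to all large ones. It does extend in another direction.

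\begin{thmB}
Every infinite algebraically bounded field is finitely undecidable.
\end{thmB}

We prove \emph{Theorem B} in \S\ref{sab}, where we also settle the P$p$C case. \emph{Theorem A} is proved in \S\ref{sfa}, independently of \S\ref{sab}. There a ternary relation is coded in a field by the absence of rational points on certain curves. One sentence makes this relation describe runs of a Turing machine, and the runs enforce a recursively enumerable list of $\forall\exists$-sentences. By the recursion theorem, this list can consist of the axioms for existential closedness of the very structure being described.

Several ingredients are borrowed. Replacing an axiom scheme by one sentence with extra predicates goes back to Kleene and Craig \& Vaught \cite{CV}. Running machines inside finitely axiomatised theories which see them only locally goes back to Hanf \cite{H} and Peretyat'kin \cite{Pe}. On the algebraic side the closest work is that of Johnson \& Ye \cite{JY} on curve-excluding fields. From them we take the idea of building a model complete field by forbidding points on curves of genus at least two, the use of degree bounds to make this first-order, and the use of Weil restriction.

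\section{Preliminaries on Undecidability and Completeness}

We use the following two results in the form recorded in \cite[\S1, \S2]{T1}. Countability in the second comes from L\"owenheim--Skolem.

\begin{fact}[Tarski]\label{tarski}
If a field interprets, with parameters, a model of Robinson arithmetic, then every subtheory of its theory is undecidable.
\end{fact}

\begin{fact}[{Ziegler \cite[p.\ 270]{Z}}]\label{ziegler}
For each characteristic $p$ and prime $q\neq p$ there is a countable field of characteristic $p$ which interprets, with parameters, a model of Robinson arithmetic, and whose proper finite extensions all have degree divisible by $q$.
\end{fact}

Let $W_e$ be the $e$-th recursively enumerable (r.e.) set. By Kleene's \emph{recursion theorem}, if sets $A(e)$ are r.e.\ uniformly in $e$, then $W_e=A(e)$ for some $e$. By \emph{Robinson's test}, if each model of a theory is existentially closed in every larger model, then every formula is equivalent modulo the theory to an existential one.

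A field $K$ is \emph{large} if it is existentially closed in $K((t))$. PRC and P$p$C fields are large \cite{Po}.

\section{Algebraically Bounded Fields}\label{sab}

\subsection{Background}

\begin{definition}[\cite{vdD}]\label{dab}
A field $K$ is \emph{algebraically bounded} if for each formula $\psi(\bar x,y)$ there are finitely many $P_i\in K[\bar x,y]$ such that, whenever $\psi(\bar a,K)$ is finite, some $P_i(\bar a,y)$ is a nonzero polynomial vanishing on it.
\end{definition}

This property passes to elementary extensions. It holds if, in all elementary extensions of $K$, model-theoretic and relative field-theoretic algebraic closure agree \cite[\S2]{JYnote}.

Let $S(G_K)$ denote the complete inverse system of the absolute Galois group of $K$. The next statement is the case $E=K_1$ of \cite[Theorems 4.6 \& 5.6]{T2}, which rest on work of Cherlin--van den Dries--Macintyre, Ershov, Jarden and K\"unzi.

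\begin{fact}\label{elem}
An extension $K\subseteq K'$ of PRC fields, or of P$p$C fields, of characteristic $0$ is elementary if and only if it is regular and the induced map $S(G_K)\to S(G_{K'})$ is elementary.
\end{fact}

\begin{lem}\label{ppc}
PRC and P$p$C fields of characteristic $0$ are algebraically bounded.
\end{lem}

\begin{proof}
Both classes are elementary. So it suffices to take such a field $K$ and an element $b\in K$ transcendental over a subfield $F$, and to show $b\notin\operatorname{acl}(F)$. Choose a derivation $\partial$ of $K$ over $F$ with $\partial b=1$. Embed $K((t))$ over $K$ in some $K^*\succ K$, and let $\sigma:K\to K^*$ be the Taylor morphism $a\mapsto\sum_n\partial^n(a)t^n/n!$.

The extension of $\partial$ to $K^{\alg}$ preserves each finite extension of $K$ and commutes with $G_K$. Hence the same formula extends $\sigma$ to $K^{\alg}\to K^{\alg}K^*$, and $\gamma\sigma(a)=\sigma(\gamma a)$ for $\gamma\in G_{K^*}$. Thus $K^*/\sigma K$ is regular, and $\sigma$ induces the same map $S(G_K)\to S(G_{K^*})$ as the inclusion does. By \emph{Fact \ref{elem}}, $\sigma$ is elementary. It fixes $F$ and sends $b$ to $b+t\notin K$, so $b\notin\operatorname{acl}(F)$.
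\end{proof}

\subsection{Results}

\begin{proof}[Proof of Theorem B]
Let $K$ be infinite and algebraically bounded, and let $K\models\varphi$, where $\varphi$ is written using $\neg,\wedge,\exists$. We may assume $K$ is $\aleph_1$-saturated. Apply \emph{Definition \ref{dab}} to each $\psi$ such that $\exists y\,\psi$ is a subformula of $\varphi$. Let $k_0$ be the field generated by the coefficients of the resulting polynomials. Choose a prime $q$ exceeding their degrees, the characteristic, and the degree of $k_0$ over the field generated by some transcendence basis.

Let $Z$ be given by \emph{Fact \ref{ziegler}}, let $\Gamma=\Z_{(q)}$, and let $(\Omega,v)$ be the Hahn field $Z((t^\Gamma))$. It is henselian and defectless, so its proper finite extensions have degree divisible by $q$. Its balls are uncountable. The field $Z$ is perfect and not algebraically closed, so it has a monic separable irreducible polynomial $\bar g$ of degree $n$ divisible by $q$.

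Call a countable subfield $F\subseteq K$, together with an embedding in $\Omega$, a \emph{match}. A match extends to $F(b)$ if $b\in K$ has degree less than $q$ over $F$. It also extends if $b$ is transcendental over $F$, and then the image of $b$ can be put in any given ball. In particular there is a match on $k_0$.

Let $g\in K[T]$ be monic of degree $n$, with $n$ roots in $K$ algebraically independent over $k_0$. Its non-leading coefficients are also algebraically independent, so we can extend the match so that $g$ reduces to $\bar g$. Extend it again to contain some $\tau$ with $v(\tau)=1$.

Let $N(x_1,\dots,x_n)$ be the norm form of $F[T]/(g)$ in the power basis. Over $K$ it is a product of $n$ independent linear forms. Over $\Omega$ it is the norm of an unramified extension, so its nonzero values have valuation in $q\Gamma$.

Suppose $a\in F$ and $v(a-1)>0$. The hypersurface $N=a$ is $K$-isomorphic to $\mathbb G_m^{n-1}$. It is therefore geometrically integral and has a $K$-point generic over $F$. It also has an $\Omega$-point generic over $F$. Indeed, the reduction of $N$ takes the value $1$ at $(1,0,\dots,0)$, and its differential there is the trace, which is nonzero. So we may lift $n-1$ suitable coordinates to elements algebraically independent over $F$, and find the remaining one by Hensel's lemma. Sending one generic point to the other extends the match so that $a$ becomes a value of $N$.

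Finally, let $\exists y\,\psi$ be a subformula of $\varphi$, and let $\psi(\bar a,K)\ne\emptyset$ with $\bar a$ in $F$. This set contains an element transcendental over $F$ if it is infinite, and one of degree less than $q$ if it is finite. In either case the match extends to include a witness.

The union of a suitable countable chain is thus a match $F$ with residue field $Z$, in which every $a$ with $v(a-1)>0$ is a value of $N$, and which contains all these witnesses. By the Tarski--Vaught argument, $F\models\varphi$. Since $v(\tau x^q)\notin q\Gamma$ for $x\neq0$,
\[
I=\{x\in F: 1+\tau x^q\in N(F^n)\}=\{x\in F:v(x)>-1/q\}.
\]
As $\Gamma$ is archimedean, $\{a\in F:aI\subseteq I\}$ is the valuation ring of $F$. So $F$ interprets $Z$ with parameters, and \emph{Fact \ref{tarski}} applies.
\end{proof}

\begin{cor}
Every P$p$C field is finitely undecidable. So are, in $\LL_r$, all fields of characteristic $0$ with a nontrivial henselian valuation, and all curve-excluding fields.
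\end{cor}

\begin{proof}
In characteristic $0$ these fields are algebraically bounded, by \emph{Lemma \ref{ppc}}, \cite{vdD} and \cite{JY} respectively. A P$p$C field of positive characteristic is PAC, and is covered by \cite{T2}.
\end{proof}

\section{Finitely Axiomatisable Fields}\label{sfa}

Fix the characteristic $p$, with prime field $\mathbb F$. Fix distinct primes $\ell,q\geq5$ different from $p$, and put $m=100\ell q^2$. Let $S=\{s_1,\dots,s_m\}$ be a set of indeterminates and $k=\mathbb F(S)$. A field is \emph{admissible} if it is a regular extension of $k$.

\subsection{Background: a family of curves}

For a triple $z=(z_1,z_2,z_3)$ put
\[
h(x)=s_1\prod_{s\in S}(x-s),\qquad f_z(x)=x^3+z_1x^2+z_2x+z_3,
\]
and let $D_z$ be the affine curve
\[
y^\ell=h(x),\qquad w^q=f_z(x).
\]
It is geometrically integral. We call $z\in F^3$ \emph{barren in $F$} if $D_z(F)=\emptyset$.

Write $X(F)$ for the set of $x\in F$ such that $h(x)$ is an $\ell$-th power in $F$. In an admissible field, neither $s_1$ nor $h(0)$ is an $\ell$-th power. The curve $y^\ell=h(x)$ has genus $g_0$, where $2g_0-2=m(\ell-1)-2\ell$.

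We record two observations about an algebraically closed field $\Omega\supseteq k$.
\begin{itemize}
\item[(K)] For distinct $z\in\Omega^3$, the degree $q$ extensions $\Omega(x,f_z(x)^{1/q})$ of $\Omega(x)$ are distinct. For if $f_{z'}/f_z^j$ is a $q$-th power, comparing degrees gives $j\equiv1\pmod q$. All multiplicities of roots are less than $q$, so $f_z=f_{z'}$.
\item[(U)] Let $E/\Omega$ be finitely generated and $x\in X(E)\setminus\Omega$. Then $x=\xi^\pi$, where $d\xi\neq0$ and $\pi$ is a power of $p$ (with $\pi=1$ if $p=0$). As $\ell\ne p$, there is $\eta\in E$ with $\eta^\ell=h_\pi(\xi)$, where $h_\pi$ is obtained by taking $\pi$-th roots of the coefficients of $h$. The field $\Omega(\xi,\eta)$ has genus $g_0$.
\end{itemize}

\begin{lem}\label{addpoint}
Let $F$ be admissible and let $z,z'\in F^3$ be distinct. If $z'$ is barren in $F$, it is barren in $F(D_z)$.
\end{lem}

\begin{proof}
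Write $F(D_z)=F(x,y,w)$, and suppose $(x',y',w')$ is a point of $D_{z'}$ over this field. Since $F(D_z)/F$ is regular, $x'$ is transcendental over $F$. Put $\Omega=F^{\alg}$, $E_0=\Omega(x,w)$ and $E=E_0(y)$. Write $x'=\xi^\pi$, with $\eta$ as in (U).

The cover $E_0/\Omega(x)$ is tame with at most four branch points. By Riemann--Hurwitz, $g(E_0)<q$ and
\[
2g(E)-2\leq q(2g_0-2)+4\ell q<(q+1)(2g_0-2).
\]
As $E/\Omega(\xi,\eta)$ is separable, its degree is therefore at most $q$. So $[E:\Omega(\xi)]\leq\ell q$.

If $\xi\notin E_0$ then $E=E_0(\xi)$, and Castelnuovo's inequality \cite[Theorem 3.11.3]{St} gives
\[
g(E)\leq\ell\, g(E_0)+(\ell-1)(\ell q-1)\leq\ell^2q<g_0,
\]
which is absurd. So $\xi\in E_0$ and $[E_0:\Omega(\xi)]\leq q$. Since $g(E_0)<g_0$, we have $E=E_0(\eta)$. Let $G$ be an irreducible polynomial over $\Omega$ with $G(x,\xi)=0$. It has degree between $1$ and $q$ in each variable.

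Let $s\in S$ with $f_z(s)\neq0$. A place of $E_0$ above $x=s$ is unramified over $\Omega(x)$, so it ramifies in $E_0(y)=E_0(\eta)$. As $\ell\mid m$, the value of $\xi$ there is a root of $h_\pi$. Thus $G(s,(s')^{1/\pi})=0$ for some $s'\in S$. In particular, $s$ and $s'$ are interalgebraic over the field $k_G$ generated over $\mathbb F$ by the coefficients of $G$.

Suppose $x'\neq x$. Then $G(Y^\pi,Y)\neq0$, so $s=s'$ forces $s$ to be algebraic over $k_G$. Hence, with at most three exceptions, each element of $S$ is algebraic over $k_G$ or interalgebraic over $k_G$ with another element of $S$. Counting transcendence degrees over $\mathbb F$ gives $m\leq(q+1)^2+m/2+3$, which is false.

So $x'=x$. The cyclic extension $E/\Omega(x)$ has only one subextension of degree $q$, and (K) gives $z'=z$, a contradiction.
\end{proof}

\begin{lem}\label{product}
Let $F$ be the free compositum of regular extensions $F_1,\dots,F_n$ of a field $F_0\supseteq k$. Then $X(F)\subseteq F_1\cup\dots\cup F_n$.
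\end{lem}

\begin{proof}
We may assume that $n=2$ and that the $F_i$ are finitely generated over $F_0$. Since $F/F_i$ is regular, we may also extend scalars and assume $F_0$ algebraically closed. Take $x\in X(F)\setminus F_0$, and $\xi,\eta$ as in (U). The forms $\omega=d\xi/\eta\neq0$ and $\xi\omega$ come from regular forms on the smooth projective model of $\eta^\ell=h_\pi(\xi)$.

Let $U_i$ be the smooth locus of a normal projective model of $F_i$. A rational map from $U_1\times U_2$ to a projective curve is defined in codimension one, so both forms are regular on $U_1\times U_2$. Regular functions on $U_i$ are constant. By the K\"unneth formula, $\omega=\omega_1+\omega_2$ and $\xi\omega=\omega_1'+\omega_2'$, where $\omega_i,\omega_i'$ are forms on $U_i$. Then $\omega_i'=\xi\omega_i$ for both $i$. For an $i$ with $\omega_i\ne0$, this gives $\xi\in F_i$.
\end{proof}

\begin{lem}\label{preserve}
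Let $F$ be admissible. Each of the following fields $F'$ is admissible, and a triple $z$ barren in $F$ remains barren in $F'$, provided in case \emph{(c)} that $z\notin k^3$.
\begin{itemize}
\item[(a)] $F(t_1,\dots,t_n)$, for indeterminates $t_i$.
\item[(b)] $F((t))$.
\item[(c)] The free compositum over $k$ of $F$ and an admissible field $F_2$.
\item[(d)] $F(V)$, where $V$ is the Weil restriction $\operatorname{Res}_{L/F}D_{z'}$, for $z'\in F^3$ and a proper finite separable extension $L/F$.
\item[(e)] $F(t,(a-s_1t^p)^{1/p})$, where $p>0$ and $a\in F\setminus F^p(S)$.
\end{itemize}
Moreover, in \emph{(a)}, a triple $(z_1,z_2,z_3)$ is barren if $z_1\in F$ and $z_2,z_3$ are distinct elements of $F\cup\{t_1,\dots,t_n\}$, not both in $F$.
\end{lem}

\begin{proof}
(a) By L\"uroth's theorem $X(F')=X(F)$, and $F$ is algebraically closed in $F'$. For the final assertion, any $x\in X(F)$ is nonzero. So $f_z(x)$ is a polynomial of degree one in the $t_i$, and is not a $q$-th power.

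(b) If $x\in X(F')$ had a pole, $s_1$ would be an $\ell$-th power in $F$. So a point of $D_z(F')$ is integral, and reduces to a point of $D_z(F)$.

(c) Let $(x,y,w)\in D_z(F')$. We may assume $F_2/k$ is finitely generated. As $x\notin F$, \emph{Lemma \ref{product}} gives $x\in F_2\setminus k$. Each $\tau\in\operatorname{Aut}(F^{\alg}/k)$ acts on $F^{\alg}F_2$ fixing $F_2$, so $f_{\tau z}(x)$ is a $q$-th power there. Some entry of $z$ is transcendental over $k$, so there are infinitely many triples $\tau z$. By (K), the finitely generated extension $F^{\alg}F_2$ of $F^{\alg}(x)$ has infinitely many separable subextensions of degree $q$. This is impossible.

(d) Over the separable closure, $V$ is a product of $[L:F]$ copies of $D_{z'}$, permuted transitively by $G_F$. So $F'/F$ is regular. By \emph{Lemma \ref{product}}, any $x\in X(F')$ is a function on one factor. Being $G_F$-invariant, it is a function on each factor, hence constant.

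(e) The set $S\cup\{a-s_1t^p\}$ is $p$-independent in $F(t)$, so $S$ is $p$-independent in $F'$. Suppose $b\in F'\setminus F$ is algebraic over $F$. Then $F'=F(b)(t)$ and $[F(b):F]=p$. As $a^{1/p}-s_1^{1/p}t\in F'$, both $a^{1/p}$ and $s_1^{1/p}$ lie in $F(b)$, contradicting $p$-independence. So $F$ is algebraically closed in $F'$, and $F'$ is admissible. Finally $F'\subseteq F^{\alg}(t)$, so $X(F')=X(F)$.
\end{proof}

A finitely generated regular extension $F/M$ has a \emph{presentation} $F=M(t_1,\dots,t_n,u)$. By this we mean that $\bar t$ is algebraically independent and $g(\bar t,u)=0$, where $g\in M[\bar T,U]$ is absolutely irreducible, and is monic and separable in $U$. The presentation has \emph{size at most $d$} if $n,\deg g\leq d$. An element of $F$ has \emph{size at most $d$} if it equals $P(\bar t,u)/Q(\bar t)$, where $\deg P,\deg Q\leq d$ and $\deg_UP<\deg_Ug$.

The next bound is an argument of Mason--Stothers type.

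\begin{lem}\label{bound}
There is a computable function $b$ with the following property. Suppose $M$ is admissible, $F/M$ has a presentation of size at most $d$, and the entries of $z\in F^3$ have size at most $d$. Then the coordinates of all points of $D_z(F)$ have size at most $b(d)$.
\end{lem}

\begin{proof}
In this proof, ``bounded'' means bounded above by a computable function of $d$. The total degree on $M(\bar t)$ is the negative of a valuation. Extend it to the algebraic closure, so that the conjugates of $u$ have degree at most $d$.

Call $a\in F$ \emph{controlled} if, for some nonzero $c\in M[\bar t]$ of bounded degree, $ca$ is integral over $M[\bar t]$ and has conjugates of bounded degree. Elements of bounded size are controlled. So are sums and products of two controlled elements, and their $\ell$-th and $q$-th roots in $F$.

Conversely, a controlled element $a$ has bounded size. To see this, write $ca=\sum_j\lambda_ju^j$ over $M(\bar t)$, and let $\delta$ be the Vandermonde determinant of the conjugates of $u$. By Cramer's rule, $\delta^2\lambda_j$ is integral over $M[\bar t]$ and has bounded degree. So it is a polynomial of bounded degree, as is $D=\delta^2$.

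It remains to show that each $x\in X(F)$ is controlled. Let $P$ be the irreducible polynomial over $M$ vanishing at $(\bar t,x)$. It suffices to bound its degree in each $T_i$, since we can then take for $c$ its leading coefficient in the last variable. Suppose $T_i$ occurs in $P$, and put $M_i=M(t_j:j\neq i)$. Then $x$ is transcendental over $M_i$, and $\deg_{T_i}P\leq H:=[F:M_i(x)]$.

As $M/k$ is separable, there is a derivation $\partial$ of $M$ with $\partial s_1=1$ and $\partial s_j=0$ for $j>1$. Extend it to $F$ by $\partial\bar t=0$. Let $\mathcal O$ be the integral closure of $M_i[t_i]$ in $F$. We have $D\mathcal O\subseteq M_i[t_i,u]$. Also $D\,\partial u\in\mathcal O$, because $(\partial g/\partial U)(\bar t,u)$ divides $D$ in $\mathcal O$. Hence $D^2\partial\mathcal O\subseteq\mathcal O$. The same argument applies at infinity, with $1/t_i$ and $u/t_i^d$ in place of $t_i$ and $u$.

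So the function field $F/M_i$ has an effective divisor $\sum_\nu A_\nu\nu$, of bounded degree $A$, such that $\ord_\nu\partial a\geq-A_\nu$ whenever $\ord_\nu a\ge0$. Factoring out a power of a uniformiser gives
\[
\ord_\nu\partial a\geq\ord_\nu a-1-A_\nu\qquad(a\in F^\times).
\]
Every zero $\nu$ of $x-s_j$ has order divisible by $\ell$, so there
\[
\ord_\nu\partial(x-s_j)\geq\tfrac12\ord_\nu(x-s_j)-A_\nu.
\]
If $\partial x=0$ then $\partial(x-s_1)=-1$, and summing over the zeros of $x-s_1$ gives $H\leq2A$. Otherwise $\partial x=\partial(x-s_j)\neq0$ for all $j>1$. At a pole of $x$ we have $\ord_\nu\partial x\geq2\ord_\nu x-A_\nu$. Therefore
\[
0=\deg\operatorname{div}(\partial x)\geq\tfrac12(m-1)H-2H-A,
\]
and $H\leq A$.
\end{proof}

\subsection{Additional tools: a machine that enforces axioms}

Let $\LL$ be $\LL_r$ together with constants for $S$ and a ternary relation symbol $R$. All $\LL$-structures below are fields. Such a structure is \emph{sound} if it is admissible and every triple in $R$ is barren.

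For $1\leq i\leq9$ write $R_i(x,y)$ for $R(s_1^i,x,y)$. Let ``$\alpha(x)=y$'' abbreviate
\[
(R_7(x,1)\wedge R_1(x,y))\vee(\neg R_7(x,1)\wedge y=0),
\]
and define ``$\beta(x)=y$'' likewise with $R_2$ in place of $R_1$. When $\alpha$ and $\beta$ are functions, we regard each element $x$ as a list with entries $x[i]=\alpha(\beta^i(x))$, for $i\geq0$.

\begin{cons}[Blocks]\label{blocks}
An \emph{instruction} is one of the following finitely many quantifier-free formulae $\iota(\bar r,\bar r')$. It relates old and new values of six \emph{registers}, and includes the condition $r_j'=r_j$ for each register not said to change.
\begin{itemize}
\item \emph{Rest}: nothing changes.
\item \emph{Guess}: $r_2'$ is arbitrary.
\item For one $j\in\{3,4,5,6\}$, one of $r_j'=r_1$, \ $r_j'=r_2$, \ $r_j'=\alpha(r_j)$, \ $r_j'=\beta(r_j)$.
\item \emph{Test}: nothing changes, and a specified one of the following holds:
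\[
r_3=1,\qquad r_3+r_4=r_5,\qquad r_3r_4=r_5,\qquad r_3=s_i,\qquad r_6=0\leftrightarrow R(r_3,r_4,r_5).
\]
\end{itemize}
No instruction changes $r_1$. An \emph{execution} of a word $\iota_0\cdots\iota_{n-1}$ is a sequence $\bar r^0,\dots,\bar r^n$ satisfying each $\iota_j(\bar r^j,\bar r^{j+1})$.

Let $\forall\bar x\,\psi(\bar x)$ be a sentence with $\psi$ existential. Over fields, $\psi$ is effectively equivalent to $\exists\bar y\,\chi(\bar x,\bar y)$, where $\chi$ is a conjunction of test conditions applied to variables. Indeed, the last test replaces each $R$-atom by an equation in a new variable. One then removes inequations using inverses and disjunctions using products, and names all subterms.

The \emph{block} of the sentence is the following word. First guess. Then, for each conjunct of $\chi$, load its variables into the appropriate registers and test it. Here $x_i$ is loaded as $r_1[i]$ and $y_i$ as $r_2[i]$, by copying, applying $\beta$ $i$ times, and applying $\alpha$. If $\alpha,\beta$ are functions, then
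\begin{equation}\label{exec}
\text{the block has an execution from $\bar r$}\iff\exists c\ \chi(r_1[0],r_1[1],\dots;c[0],c[1],\dots).
\end{equation}
\end{cons}

\begin{cons}[The machine]\label{machine}
From an index $e$ we effectively build a deterministic Turing machine whose states are labelled by instructions. It starts on a blank two-way tape, never halts, and never re-enters its initial state. It enumerates the $\forall\exists$-sentences in $W_e$. For each of these it writes the block on its tape, and then scans it, passing through consecutive states whose labels spell the block. At all other times its state is labelled ``rest''. This includes time $0$ and the time immediately after each block.

Call $t$ a \emph{checkpoint} if the label at time $t$ is ``rest''. A block of length $n$ has to be written before it is scanned, so its scan starts at a time $\geq n$. Hence
\begin{equation}\label{check}
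\text{for every $t\geq0$ there is a checkpoint in $[t,2t]$.}
\end{equation}

Now slow the machine down by inserting $999$ waiting steps, using new states, before each original step. The \emph{colours} are the tape symbols, the pairs (state, symbol), two extra blanks $\triangleleft,\triangleright$, and a colour called \emph{void}. A pair whose state is an original one is \emph{marked}, and carries the instruction of that state. The \emph{origin} colour $o$ is the marked pair (initial state, blank). The colours $o,\triangleleft,\triangleright$ are \emph{initial}. We identify the colours with distinct powers of $s_1$, with $o=1$.

Let $\rho$ be the usual local rule giving the next content of a square from three adjacent non-void colours. It treats $\triangleleft,\triangleright$ as the ordinary blank and never outputs them. On triples with more than one head it outputs the blank. A \emph{tiling} is a colouring $\gamma$ of $\Z^2$ such that:
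\begin{itemize}
\item[(T1)] if $\gamma(i,j)\in\{o,\triangleright\}$ then $\gamma(i+1,j)=\triangleright$, and if $\gamma(i,j)\in\{o,\triangleleft\}$ then $\gamma(i-1,j)=\triangleleft$;
\item[(T2)] if $\gamma(i-1,j),\gamma(i,j),\gamma(i+1,j)$ are all non-void, then $\gamma(i,j+1)$ is their image under $\rho$.
\end{itemize}
A colouring is \emph{sparse} if distinct marked positions are at least $1000$ rows apart. A \emph{link} is a pair of marked positions $(v,v+(\varepsilon,1000))$ with $|\varepsilon|\leq1$.

Let $\Delta$ be the tiling with $o$ at $(0,0)$ which is void below row $0$. It displays the run of the slowed machine. It is sparse, and its marked positions are $\mu_t=(i_t,1000t)$ for $t\geq0$, where $|i_t|\leq t$. Its links are the pairs $(\mu_t,\mu_{t+1})$. Any tiling with $o$ at $(0,0)$ agrees with $\Delta$ on the rows $j\geq0$.

Let $\Delta_+$ (resp.\ $\Delta_-$) be $\triangleright$ (resp.\ $\triangleleft$) on row $0$, blank above it, and void below it. Then
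\begin{equation}\label{far}
\Delta(i,j)=\Delta_\pm(i,j)\quad\text{whenever }\pm i>\max(j,0).
\end{equation}
A \emph{template} is one of $\Delta,\Delta_+,\Delta_-$, or a sparse tiling which is void outside a finite set. By (T1), templates of the last kind contain no initial colour.
\end{cons}

\begin{definition}
Let $\Phi_e$ be the conjunction of the following $\LL$-sentences.
\begin{itemize}
\item[(F1)] The field axioms hold, and the finitely many powers of $s_1$ used above are distinct.
\item[(F2)] Each triple in $R$ has first entry among $s_1,\dots,s_1^9$. The relation $R_7$ is a function from some set, whose elements we call \emph{cells}, to the colours. The relations $R_8,R_9$ are commuting permutations of the cells. The relations $R_1,\dots,R_6$ are functions from the marked cells to the field, giving their \emph{registers}.
\item[(F3)] For the action of $\Z^2$ on cells given by $R_8$ and $R_9$, the colouring satisfies (T1) and (T2).
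\item[(F4)] Every link $(x,x')$ of cells is \emph{obeyed}: the instruction of $x$ holds between the registers of $x$ and those of $x'$.
\item[(F5)] For all $a,b$ there is a cell of colour $o$ whose first two registers are $a,b$.
\item[(F6)] A triple is in $R$ if and only if it is barren.
\item[(F7)] (Only for $p>0$.) The field $F$ has characteristic $p$, and $F=F^p(S)$.
\end{itemize}
\end{definition}

\begin{lem}\label{enforce}
$\Phi_e$ implies every $\forall\exists$-sentence in $W_e$.
\end{lem}

\begin{proof}
Let $\forall\bar x\,\psi(\bar x)$ be such a sentence, and let $\bar a$ be a tuple in a model of $\Phi_e$. By (F2), $\alpha$ and $\beta$ are functions. By repeated use of (F5), there is a cell $x$ of colour $o$ whose first register is a list beginning with $\bar a$. The colours of the cells $x+v$ form a tiling, which agrees with $\Delta$ on the rows $j\geq0$. By (F4), the registers of the cells $x+\mu_t$ execute every block in turn, and the first register never changes. So $\psi(\bar a)$ holds by \eqref{exec}.
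\end{proof}

We now describe the axioms that the machine is to enforce.

\begin{definition}
A \emph{piece} is a pair $(\gamma,B)$, with $\gamma$ a template and $B\subseteq\Z^2$ finite, such that:
\begin{itemize}
\item if $\gamma\neq\Delta$, then $B$ contains all marked positions of $\gamma$;
\item if $\gamma=\Delta$, the marked positions in $B$ are exactly $\mu_0,\dots,\mu_t$ for some checkpoint $t$.
\end{itemize}
To \emph{place} it in a field $F\supseteq k$ is to choose an injection $v\mapsto x_v$ of $B$ into $F$, and registers $\bar r(v)\in F^6$ for each marked $v\in B$. The $x_v$ are the \emph{cells} of the placed piece. Its \emph{triples} are those expressing
\[
R_i(x_v,r_i(v))\ \ (i\leq6),\qquad R_7(x_v,\gamma(v)),\qquad R_8(x_v,x_{v+(1,0)}),\qquad R_9(x_v,x_{v+(0,1)}),
\]
whenever these make sense.

Let $M$ be an admissible $\LL$-structure. A \emph{basic extension} of $M$ is a sound structure $M'$ on a finitely generated regular extension of $M$ such that:
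\begin{itemize}
\item $R^{M'}$ consists of $R^M$ and the triples of finitely many placed pieces, whose sets of cells are disjoint from each other and from $M$;
\item every link within each of these pieces is obeyed in $M'$.
\end{itemize}
Every new triple has its second entry outside $M$, so $M$ is a substructure of $M'$.
\end{definition}

\begin{lem}\label{scheme}
There is a set of sentences, r.e.\ uniformly in $e$, of the form
\[
\forall\bar c\,\bar x\,\bigl(\theta(\bar c,\bar x)\to\exists\bar y\,\varphi(\bar x,\bar y)\bigr),
\]
with $\theta$ universal and $\varphi$ quantifier-free, which has the following property. Let $M$ be admissible, $\varphi$ quantifier-free, and $\bar a$ a tuple in $M$. Then $\exists\bar y\,\varphi(\bar a,\bar y)$ holds in some basic extension of $M$ if and only if $M\models\exists\bar c\,\theta(\bar c,\bar a)$ for one of the sentences with this $\varphi$.
\end{lem}

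\begin{proof}
Pieces and their colours can be enumerated uniformly in $e$. We write one sentence for each choice of $\varphi$, a finite list of pieces, a size $d$, and the number of variables and $U$-degree of $g$. The tuple $\bar c$ lists the coefficients of $g$. It also lists the coefficients of fractions of size at most $d$ representing the cells, the registers, and a tuple $\bar b$. The formula $\theta$ says that these data describe a basic extension $M'$ in which $\varphi(\bar x,\bar b)$ holds. We check that this is, effectively, a universal condition.

Absolute irreducibility of $g$ is a quantifier-free condition, by effective quantifier elimination for algebraically closed fields. The other conditions on $g$, and nonvanishing of denominators, are also quantifier-free. So is a polynomial equation between represented elements: clear denominators and divide by the monic polynomial $g$. So is membership of $P/Q$ in $M$, which means that $P$ is proportional to $Q$.

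A represented triple $z$ lies in $R^{M'}$ if and only if it is one of the finitely many new triples, or else $z\in M^3$ and $\forall z'\in M^3\,(z=z'\to R(z'))$. It lies outside $R^{M'}$ if and only if it differs from the new triples and $\forall z'\in M^3\,(z=z'\to\neg R(z'))$. Thus every quantifier-free statement in $M'$ about represented elements is universal in $M$. This deals with $\varphi$ and with the links.

Finally, by \emph{Lemma \ref{bound}}, soundness says that for each $z$ in $R^M$ or among the new triples, no elements of size at most $b(d)$ form a point of $D_z$. This too is universal.
\end{proof}

\begin{definition}
Let $\Ax(e)$ consist of the following $\forall\exists$-sentences.
\begin{itemize}
\item[(A1)] The field is admissible. That is, it has characteristic $p$, the set $S$ is algebraically independent (and $p$-independent if $p>0$), and no irreducible polynomial of degree $>1$ over $k$ has a root.
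\item[(A2)] No cell lies in $k$. Here ``$x$ is a cell'' is the disjunction of $R_7(x,c)$ over the colours $c$.
\item[(A3)] For each $n\geq1$: suppose $(x_v)_{v\in[-n,n]^2}$ satisfies $R_8(x_v,x_{v+(1,0)})$ and $R_9(x_v,x_{v+(0,1)})$ wherever these make sense. Then the $x_v$ are distinct cells, and their colours form a sparse pattern. If $x_{(0,0)}$ is initial, this is the pattern of $\Delta$ around some position $(i,0)$.
\item[(A4)] The sentences of \emph{Lemma \ref{scheme}}.
\end{itemize}
\end{definition}

The schemes (A1)--(A3) are universal. Irreducibility over $k$ is decidable, and by \eqref{far} only $|i|\leq2n+1$ need be considered in (A3). So $\Ax(e)$ is r.e.\ uniformly in $e$. By the recursion theorem, \textbf{fix $e$ with $W_e=\Ax(e)$}, and write $\Phi$ and $\Ax$ for $\Phi_e$ and $\Ax(e)$. By \emph{Lemma \ref{enforce}},
\[
\Phi\models\Ax.
\]

\subsection{Results}

We show that $\Phi$ is consistent and complete.

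\begin{prop}\label{consistent}
$\Phi$ has a model.
\end{prop}

\begin{proof}
A \emph{stage} is a basic extension of $(k,R=\emptyset)$, together with its list of placed pieces. A stage is countable, and $\alpha,\beta$ are functions on it. It satisfies (A1) and (A2). It satisfies (A3) because a family as in (A3) is a square inside a single piece.

A stage $A'$ \emph{continues} $A$ if $A$ is a substructure of $A'$, and the placed pieces of $A'$ arise by enlarging those of $A$ and adding new ones. We claim that each of the following tasks can be accomplished in a continuation of any stage $A$. Note that obeyed links remain obeyed, as instructions are quantifier-free.

\smallskip
(1) \emph{Given $z\in A^3\setminus R$, put a point on $D_z$.} Use \emph{Lemma \ref{addpoint}}, leaving $R$ unchanged.

(2) \emph{If $p>0$, put a given $a\in A$ into $(A')^p(S)$.} If it is not already in $A^p(S)$, use \emph{Lemma \ref{preserve}}(e), leaving $R$ unchanged.

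(3) \emph{Given $a,b\in A$, add a cell of colour $o$ with first two registers $a,b$.} Place $(\Delta,\{\mu_0\})$ at a new indeterminate, with registers $(a,b,0,0,0,0)$. Soundness follows from \emph{Lemma \ref{preserve}}(a) and the final assertion of that lemma.

(4) \emph{Given $\forall\bar x\,\psi(\bar x)$ in $\Ax$ and $\bar a$ in $A$, make the existential formula $\psi(\bar a)$ true.} Only (A4) needs attention. If the relevant instance of $\theta$ fails in $A$, there is nothing to do. If it holds, \emph{Lemma \ref{scheme}} gives a basic extension of $A$ in which the conclusion holds. That extension is a stage continuing $A$.

(5) \emph{Enlarge a given placed piece $(\gamma,B)$ to include a given position $v\notin B$.} If $v$ is unmarked, place it at a new indeterminate. This is sound as in (3).

If $v$ is marked then $\gamma=\Delta$, and it suffices to advance the piece from its checkpoint $t$ to the next checkpoint $t'$. The instructions at times $t,\dots,t'-1$ are a rest, followed either by nothing or by the block of a sentence of $W_e=\Ax$. In the latter case, use (4) to obtain witnesses for this sentence at the initial entries of the list $r_1(\mu_t)$. Then use (3) repeatedly to obtain a list beginning with these witnesses. Neither step alters existing pieces or the entries of existing lists. By \eqref{exec}, the instructions now have an execution from $\bar r(\mu_t)$. Place $\mu_{t+1},\dots,\mu_{t'}$ at new indeterminates, with the registers given by this execution. Again this is sound as in (3).

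\smallskip
Build a chain of stages in which each of the countably many tasks that arise is eventually accomplished, and let $M$ be its union. By (5), the cells of $M$ form disjoint copies of $\Z^2$, coloured by templates, with all links obeyed. So (F1)--(F4) hold. Task (3) gives (F5), soundness and task (1) give (F6), and task (2) gives (F7).
\end{proof}

Call a sound model of (F1)--(F4), (A2) and (A3) a \emph{frame}. Every model of $\Phi$ is a frame.

In a frame, $\Z^2$ acts freely on the cells, and each orbit carries a sparse tiling. An orbit containing an initial cell carries a translate of $\Delta$, $\Delta_+$ or $\Delta_-$. Indeed, by (A3), its pattern of radius $n$ around that cell is that of $\Delta$ around some $(a_n,0)$. Along a subsequence, $a_n$ is constant or tends to $\pm\infty$.

The next proposition is the heart of the argument. To copy finitely many cells we must obey the links near them. Their instructions may mention further cells, which have further links near them. Sparseness makes this process stop.

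\begin{prop}\label{ec}
Let $M\models\Phi$ be a substructure of a frame $N$, with $N/M$ regular. Then $M$ is existentially closed in $N$.
\end{prop}

\begin{proof}
Let $N\models\varphi(\bar a,\bar b)$, with $\bar a$ in $M$ and $\varphi$ quantifier-free. By lengthening $\bar b$, we may assume that $R$ is applied only to variables in $\varphi$. By (A4), it suffices to satisfy $\exists\bar y\,\varphi(\bar a,\bar y)$ in a basic extension of $M$.

By (F2) in $M$ and in $N$, the neighbours and registers of a cell of $M$ lie in $M$. So the \emph{new} cells, those outside $M$, form a union of orbits. We regard them as a graph with edges $R_8,R_9$, and use the $\ell^\infty$-distance within each orbit. For a connected set $Z$ of $n\geq1$ new cells, let $Z^+$ be the set of cells within distance $13n$ of $Z$.

\smallskip
\textsc{Step 1}: \emph{For suitable coordinates on the orbit of $Z$, there is a piece $(\gamma_Z,B_Z)$ such that $Z\subseteq B_Z\subseteq Z^+$ and $\gamma_Z$ agrees on $B_Z$ with the colouring of $N$.}

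Fix $x\in Z$, so that $Z\subseteq x+[-n,n]^2$. The triangle
\[
T=x+\{(i,j):j\geq-n,\ |i|+j\leq2n\}
\]
contains $Z$ and lies within distance $3n$ of $x$.

Suppose $T$ has no initial cell. Keep the colours on $T$ and make all other positions void. Then (T1) is vacuous. Also (T2) holds, because if three consecutive positions of a row lie in $T$, so does the position above the middle one. We obtain a template $\gamma_Z$, and take $B_Z=T$.

Otherwise, choose coordinates in which the orbit is coloured by $\Delta$ or $\Delta_\pm$. Then $x=(i,j)$ with $|j|\leq3n$, so $Z$ lies in the rows $\leq4n$. If the colouring is $\Delta_\pm$, or if it is $\Delta$ and $|i|>5n$, then by \eqref{far} it agrees on $Z$ with $\Delta_+$ or $\Delta_-$. Take that template, with $B_Z=Z$.

In the remaining case, put $t=\lfloor4n/1000\rfloor$ and use \eqref{check} to choose a checkpoint $t'\in[t,2t]$. Take $\gamma_Z=\Delta$ and $B_Z=Z\cup\{\mu_0,\dots,\mu_{t'}\}$. This is a piece, since the marked positions of $Z$ are among $\mu_0,\dots,\mu_t$. The added positions are within $8n$ of $(0,0)$, hence within $13n$ of $x$.

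\smallskip
\textsc{Step 2}: \emph{Closing off.}

Let $c(Z)$ be the set of new cells that occur as a register of an end of a link contained in $Z^+$. The top and bottom rows of $Z^+$ are less than $27n$ apart. By sparseness, $Z^+$ contains at most $27n/1000$ links. Each link has twelve registers, so
\[
|c(Z)|\leq|Z|/2.
\]
Moreover, $Z\subseteq Z'$ implies $c(Z)\subseteq c(Z')$.

Let $Y_0$ be the set of new cells in $\bar b$. Let $Y_{i+1}$ be the union of $Y_0$ and the sets $c(Z)$, for $Z$ a connected component of $Y_i$. By induction, the $Y_i$ increase and $|Y_i|\leq2|Y_0|$. So they stabilise at a finite set $Y$, which contains $c(Z)$ for each of its components $Z$.

\smallskip
\textsc{Step 3}: \emph{The basic extension.}

Let $F_0\subseteq N$ be generated over $M$ by $\bar b$, by $Y$, and by the registers of the marked cells in the sets $B_Z$, for $Z$ a component of $Y$. Place each $(\gamma_Z,B_Z)$ as follows. A cell of $Z$ is placed at itself. Each position of $B_Z\setminus Z$ is placed at its own new indeterminate, with different indeterminates for different $Z$. Registers are as in $N$.

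Let $M'$ be $F_0$ with these indeterminates adjoined, where $R^{M'}$ consists of $R^M$ and the triples of the placed pieces. The field $M'$ is finitely generated and regular over $M$. The sets of cells of the pieces are disjoint from each other and from $M$.

A triple of $R^{M'}$ involving no indeterminate lies in $R^N$. It is thus barren in $F_0$, and so in $M'$ by \emph{Lemma \ref{preserve}}(a). The other triples are barren by the final assertion of that lemma. So $M'$ is sound.

Let $U$ be $F_0$ with the new cells outside $Y$ removed. We claim that $R^{M'}$ and $R^N$ agree on $U^3$. One inclusion was just noted. Conversely, a triple of $R^N\cap U^3$ expresses some $R_i(x,y)$, where $x$ is a cell in $M\cup Y$. If $x\in M$, the triple is in $R^M$. If $x\in Y$ and $i\leq7$, it is a triple of the piece containing $x$. If $x\in Y$ and $i\in\{8,9\}$, then $y$ is a new cell in $U$. So $y$ lies in the same component of $Y$ as $x$, and again the triple belongs to that piece.

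The set $U$ contains $M$ and $\bar b$. By Step 2, it also contains the registers of both ends of every link in the pieces. In instructions, $R$ is applied only to registers and elements of $k$. Hence these links are obeyed in $M'$, as they are in $N$. Likewise $M'\models\varphi(\bar a,\bar b)$. Thus $M'$ is the required basic extension.
\end{proof}

\begin{thm}\label{complete}
The sentence $\Phi$ axiomatises a complete and model complete $\LL$-theory, whose models are large fields.
\end{thm}

\begin{proof}
Let $M\subseteq N$ be models of $\Phi$. We first show that $N/M$ is regular. If $p>0$, then $S$ is a $p$-basis of both fields, so the extension is separable.

Suppose $N$ contains a proper finite extension $L$ of $M$. By (F5) there is some $z\in R^M$. Put $V=\operatorname{Res}_{L/M}D_z$. By \emph{Lemma \ref{preserve}}(d), $(M(V),R^M)$ is a basic extension of $M$, with no pieces. By (A4), $V(M)\neq\emptyset$. But $V(M)=D_z(L)\subseteq D_z(N)$, which contradicts the soundness of $N$.

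So $N/M$ is regular. By \emph{Proposition \ref{ec}} and Robinson's test, the theory is model complete.

Next let $M_1,M_2\models\Phi$. Let $N$ be their free compositum over $k$, with $R^N=R^{M_1}\cup R^{M_2}$. We have $M_1\cap M_2=k$, and no cell lies in $k$. So both $M_i$ are substructures of $N$, and the cells of $N$ are the disjoint union of theirs. By \emph{Lemma \ref{preserve}}(c), $N$ is sound. Hence $N$ is a frame, regular over each $M_i$. By \emph{Proposition \ref{ec}}, $M_1$ and $M_2$ satisfy the same existential sentences. By model completeness, $M_1\equiv M_2$. Together with \emph{Proposition \ref{consistent}}, this gives completeness.

Finally, if $M\models\Phi$, then $(M((t)),R^M)$ is a frame by \emph{Lemma \ref{preserve}}(b), and it is regular over $M$. By \emph{Proposition \ref{ec}}, $M$ is existentially closed in $M((t))$. So $M$ is large.
\end{proof}

\begin{proof}[Proof of Theorem A]
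In $\Phi$, replace $R(z)$ everywhere by
\[
\neg\exists x\,y\,w\,\bigl(y^\ell=h(x)\wedge w^q=f_z(x)\bigr),
\]
and then quantify $s_1,\dots,s_m$ existentially. The result is an $\LL_r$-sentence $\sigma$. By (F6), its models are exactly the $\LL_r$-reducts of models of $\Phi$. They exist by \emph{Proposition \ref{consistent}}. They contain $k$, so they are infinite of characteristic $p$. By \emph{Theorem \ref{complete}}, they are large and all elementarily equivalent.
\end{proof}

\begin{cor}
In every characteristic there is a large field which is not finitely undecidable. Problems \ref{p1} and \ref{p2} both have positive answers.
\end{cor}

\begin{proof}
The consequences of $\sigma$ form a complete r.e.\ theory, which is therefore decidable.
\end{proof}

\begin{remark}
By \emph{Theorem B}, no field as in \emph{Theorem A} can be algebraically bounded. In our examples this is visible directly, since $(\alpha,\beta)$ is a definable surjection $M\to M^2$. For $p>0$ our examples are imperfect. We do not know whether an infinite perfect field of positive characteristic can be finitely axiomatisable.
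\end{remark}

\end{document}
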